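\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{main}{Main Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pf}{\noindent Proof: }

\begin{document}

\title{The Components of the Severi Varieties of $K3$ Surfaces\\ in Non-Primitive Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Preliminary}

The universality theorem, conjectured in [Got] and treated in [Liu], [Tz] and [KST], counts the $\delta$-nodal curves in a general $\delta$ dimensional subsystem of a sufficiently ample linear system. That number is the degree of a Severi variety. Much less is known about the variety than about its degree, beginning with Severi's own question: what are its irreducible components?

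Harris [Ha] proved irreducibility for the plane. For a general $K3$ surface, Bruno and Lelli-Chiesa [BL] proved it in the primitive class, for geometric genus at least four. The other known results on $K3$ surfaces, [Kei], [Kem], [CD], ask the number of nodes to be at most about a quarter of the arithmetic genus. Dedieu [De] showed that a self rational map of degree greater than one produces extra components in large multiples of the polarization. He conjectured ([De], Conjecture 2) that the universal Severi variety of a large multiple is irreducible whenever the geometric genus is at least a fixed fraction of the arithmetic genus.

In this paper we determine all the components in Dedieu's range, on every $K3$ surface of Picard rank one. Rational maps from $K3$ surfaces turn out to be the only source of reducibility.

Let $S$ be a complex projective $K3$ surface with $\Pic(S)={\bf Z}H$ and $H$ ample. Put $e=H^2$ and $p_a(m)=1+em^2/2$. Let $V(m,g)\subset |mH|$ be the closure of the set of integral nodal curves of geometric genus $g$.

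A {\it cover} of $S$ is a dominant rational map $\varphi:S'\dashrightarrow S$ from a projective $K3$ surface. Then $\Pic(S')={\bf Z}H'$ with $H'$ ample, and we write
$$k=\deg\varphi,\qquad e'=H'^2,\qquad \varphi_{\ast}H'=aH.$$
A family of curves {\it lifts} to $\varphi$ if its general member is the birational image of a curve on $S'$. It is {\it unliftable} if it lifts to no cover of degree greater than one.

\begin{main}\label{main}
For every $\epsilon>0$ there is an $m_0$, depending only on $e$ and $\epsilon$, such that the following holds when $m\geq m_0$ and $\epsilon p_a(m)\leq g\leq p_a(m)$.

(i). $V(m,g)$ has exactly one unliftable component.

(ii). The components of $V(m,g)$ are in bijection with the isomorphism classes of covers $\varphi$ for which $a$ divides $m$ and $g\leq 1+e'(m/a)^2/2$. The component attached to $\varphi$ is the image of the unliftable component of genus $g$ in $|(m/a)H'|$.
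\end{main}

\begin{cor}\label{cor; irr}
(i). On every such $S$, the variety $V(m,g)$ is irreducible when $m$ is large and the number of nodes is less than $\frac23(p_a(m)-1)$.

(ii). $V(m,g)$ is irreducible throughout the range of the main theorem, for every $\epsilon$, if and only if $S$ has no cover of degree greater than one.
\end{cor}

The theorem of Karzhemanov and Konovalov [KK] states that a dominant rational map from a smooth projective surface with trivial canonical class to a very general projective $K3$ surface is an isomorphism. For self maps see [Ch]. Granting this theorem, corollary \ref{cor; irr} (ii) gives Dedieu's conjecture, in the stronger form of irreducibility on a single very general surface. We do not reprove [KK], and nothing else in the paper depends on it.

As in [Ha] and [CH], we force a curve to split off and then move nodes through triple points. On a $K3$ surface the limits may contain multiple curves, and rigid rational curves whose singularities are unknown. Most of our work goes into controlling such limits without describing them.

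Section \ref{section; review} fixes the language. In section \ref{section; energy} we bound the codimension of the degeneration loci by a maximum principle. The use of differentials with real periods is borrowed from Grushevsky and Krichever [GK], and the function we study is a height of the kind considered in [HJ]. In section \ref{section; motion} we show that a component attached transversally to the rest of a limit moves freely. Section \ref{section; cover} treats covers and the triple point move. The induction is carried out in section \ref{section; proof}. The appendix returns to the enumeration of nodal curves.

\subsection{A Table of Our Notations}

\noindent $\bullet$ $\deg C$--the integer $m$ with $C\in |mH|$.

\noindent $\bullet$ $g(C)$--the geometric genus of an integral curve. Its gonality is that of its normalization.

\noindent $\bullet$ $\Gamma$--the sum of the geometric genera of the distinct components of a divisor. A {\it reduced component} is one of multiplicity one.

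\noindent $\bullet$ $\df(Y)=\Gamma(Y)-\dim Y$--the defect of a family $Y$.

\noindent $\bullet$ $I_q(C,P)$--the local intersection number at $q$.

\noindent $\bullet$ $\omega$--a nonzero holomorphic two-form on $S$.

\noindent $\bullet$ $W$, $X$--a maximal family (see section \ref{section; review}) and its normalization.

\noindent $\bullet$ $W'+P$--the set of divisors $C+P$ with $C\in W'$.

\section{A Brief Review about Families of Curves on $K3$ Surfaces}\label{section; review}

A {\it family} is an irreducible variety, or an irreducible analytic germ, with a finite map $y\mapsto C_y$ to some $|mH|$. Its $\Gamma$, genus and gonality are those of its general member. It is {\it full} if its defect is zero. A {\it maximal family} is a full closed subvariety of $|mH|$ whose general member is integral. We use four standard facts; see [DS] and [De] for the first two.

\medskip

\noindent (F1). Consider a general member of a family of integral curves, with normalization $\Sigma$. Contraction with $\omega$ is an injection $v\mapsto\alpha_v$ from the tangent space to $H^0(\Sigma,\omega_{\Sigma})$. If the curves lift to a smooth surface $\tilde S$ generically finite over $S$, then $\alpha_v$ vanishes on the pull-back of the ramification divisor $K_{\tilde S}$.

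Hence $\df(Y)\geq 0$ for every family. The components of a general member of a full family are general and independent members of maximal families. In a maximal family every form is an $\alpha_v$. So a general member of positive genus is immersed, and its branches meet any given curve transversally at general points. If its gonality exceeds $n$, then any $n$ of its points, distinct or infinitely near, can be displaced independently. In particular it is smooth where it meets a given curve when the gonality is at least three, and it is nodal when the gonality is at least four.

\medskip

\noindent (F2). Choose some of the nodes of a reduced nodal curve and normalize the others. Suppose that the result $T$ is connected of arithmetic genus $g$. The nearby curves which keep the normalized nodes form a smooth germ with tangent space $H^0(T,\omega_T)$. The smoothing parameter of a non-separating node of $T$ has nonzero differential on this germ.

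\medskip

\noindent (F3). If integral curves of genus $g$ specialize to $\sum k_iC_i$, then
$$g\geq \sum_{g(C_i)>0}\bigl(1+k_i(g(C_i)-1)\bigr).$$
The gonality of a reduced component of the limit is at most that of the general curve.

\medskip

\noindent (F4). An integral curve of degree $m$ and genus $g$ has gonality greater than $g/(3em)$. This follows from the Castelnuovo--Severi inequality and a general pencil in the very ample system $|3H|$.

\medskip

So in the range of the main theorem the components of $V(m,g)$ are exactly the maximal families. By [SD], $|H|$ has no base points and a general member of $|3H|$ has gonality at least four.

\subsection{The Blocks and the Necks}

Let $Z$ be a family germ at $x$ and write $C_x=C+P$, where $C$ is a reduced component. A general member of $Z$ has a unique component whose limit contains $C$. Let $\Sigma$ be its normalization. A {\it stable model} over $z\in Z$ is a limit of the maps $\Sigma\to S$ as the parameter tends to $z$. A homology class {\it vanishes} at $z$ if it is a combination of vanishing cycles in some stable model over $z$.

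Remove small balls around the points of $C\cap P$. What remains of $\Sigma$ near $C$ is a connected surface, the {\it $C$-part}. It has one boundary {\it circle} for each branch of $C$ at a point of $P$. The components of its complement in $\Sigma$ are the {\it blocks}. Each block has a limit divisor, which is at most $P$. The blocks are labelled by their circles, so they are well defined over the whole germ.

A branch is a {\it neck} if its block has nonzero limit. The neck is {\it ordinary} if it sits at an ordinary node of $C_x$. A node of $C$ is a {\it self-neck} if its two circles bound an annulus in $\Sigma$.

A regular neighborhood of $C_x$ has second homology spanned by algebraic curves, so $\omega=d\beta$ on it. The form $\beta$ is closed on every holomorphic curve there. Near an ordinary node the curves are $uw=s$, and for a circle $\gamma$ at this node
\begin{equation}\label{period}
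\oint_{\gamma}\beta=s\cdot(\mbox{a unit}).
\end{equation}
In particular the circle of an ordinary neck is nonzero in $H_1(\Sigma)$.

\subsection{Two Elementary Estimates}

\begin{lemm}\label{lemm; hensel}
Consider a holomorphic deformation of a plane curve germ $C+P$ at $q$, where $C$ and $P$ have no common component. The members which are the sum of a deformation of $C$ and a deformation of $P$ are cut out by $I_q(C,P)$ equations.
\end{lemm}

\pf Use Weierstrass polynomials in $w$, with coefficients in the Banach algebra of functions of $u$ that are holomorphic on a small disc and continuous on its closure. The derivative of the multiplication of monic polynomials is the Sylvester matrix. Its determinant is $u^I$ times a unit, where $I=I_q(C,P)$. So the derivative is injective with closed image of codimension $I$. By the implicit function theorem the products form a submanifold of codimension $I$. $\Box$

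\begin{lemm}\label{lemm; bad}
Let $C$ be a general member of a family of integral curves of defect at most $\sigma$ and of gonality greater than $2\sigma+3$. Let $E$ be a fixed effective divisor. Call $q\in C\cap E$ {\rm bad} unless it is an ordinary node of $C+E_{red}$. Then for $0\leq P\leq E$,
$$\sum_{q\ bad}I_q(C,P)\leq (2\sigma+1)\,e\deg P.$$
\end{lemm}

\pf Let $n_q$ be the sum of the multiplicities of $C$ at the points of $E$ equal or infinitely near to $q$. By Noether's formula $I_q(C,P)\leq n_q\,{\rm mult}_qP\leq n_q\,e\deg P$. It suffices to show that $\sum n_q\leq 2\sigma+1$.

A bad point which moves with $C$ is a smooth point of $E_{red}$, so it has $n_q\geq 2$. Fixing it is one condition on the family. Once $q$ is fixed, so are the infinitely near points. By (F1) on their blowing up, every $\alpha_v$ then vanishes on a divisor of degree $n_q$ over $q$.

If $\sum n_q\geq 2\sigma+2$, we can thus make all the $\alpha_v$ vanish on a divisor of degree $N\in\{2\sigma+2,2\sigma+3\}$ by fixing at most $\sigma+1$ points. The gonality exceeds $N$, so this divisor imposes $N$ independent conditions on the canonical system. Hence $g(C)-\sigma-(\sigma+1)\leq g(C)-N$, which is false. $\Box$

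\section{The Energy Function and the Defect of the Degeneration Loci}\label{section; energy}

Keep the notations $Z$, $x$, $C$, $\Sigma$. We prescribe a closed real one-form on $\Sigma$ in one of two ways.

\medskip

\noindent {\bf Type A}. Let $j\in\{1,2\}$ and let $\gamma_1,\ldots,\gamma_j$ be sums of circles on branches of $C$. We ask for period $1$ on $\gamma_1$ and, if $j=2$, period $0$ on $\gamma_2$. A stable model is {\it obstructed} if $\gamma_1$ (when $j=1$), or some $\gamma_1+c\gamma_2$ (when $j=2$), is a combination of its vanishing cycles.

\medskip

\noindent {\bf Type B}. Let $p_1$ be a general point of $C$ and $p_2$ a general point of another component, of multiplicity $n$. We assume that all $n$ sheets near $p_2$ belong to $\Sigma$. Take a small bidisc at $p_i$ in which the curves are finite over a coordinate $u_i$. We ask for the polar part $\kappa_i\,d\arg u_i/2\pi$ in these bidiscs, where $\kappa_1=n$ and $\kappa_2=-1$. We also ask for period $0$ on $j\geq 0$ circles $\gamma_1,\ldots,\gamma_j$ on branches of $C$. A stable model is {\it obstructed} if, after normalizing it and cutting along these circles, $p_1$ and the sheets near $p_2$ are not all in one connected component.

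\medskip

In both cases a model is unobstructed exactly when it carries such a form with no further periods around its nodes. Let $\Pi\subset Z$ be the set of points with an obstructed model. It is a closed analytic set, because the obstructed models form a closed union of boundary strata in a space proper over $Z$.

\begin{prop}\label{prop; energy}
Let $R$ be an irreducible component of $\Pi$. Suppose that $\gamma_1,\ldots,\gamma_j$ are independent in $H_1(\Sigma,{\bf R})$ and vanish at the general point of $R$. Then
$$\df(R)\leq \df(Z)+1-j.$$
\end{prop}

\pf Let $y$ be a general point of $R$. Work on a branch of $Z$ at $y$ which has an obstructed model over $y$.

Let $C_i$ be the distinct components of the limit of $\Sigma$ at $y$. On the normalization of each $C_i$ choose a symplectic basis of $A$-curves and $B$-curves, away from the poles and from the singular points of the support. Intersecting $\Sigma$ with the normal disc bundle over one of these curves gives a cycle on $\Sigma$, its {\it transfer}. The transfers are monodromy invariant. Their intersection matrix is the original one, multiplied on each $C_i$ by its multiplicity. They are orthogonal to all vanishing cycles.

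Therefore the $\gamma_i$ and the transfers of the $A$-curves span an invariant isotropic subspace ${\cal A}\subset H_1(\Sigma,{\bf R})$ of dimension $j+\sum g(C_i)$. Put $r=g(\Sigma)-\dim{\cal A}$. We have $\Gamma(R)\leq\Gamma(Z)-g(\Sigma)+\sum g(C_i)$, so it suffices to prove
\begin{equation}\label{codim}
\dim Z-\dim R\leq r+1.
\end{equation}

Let $Z^{\circ}$ be the complement of a proper analytic subset, chosen so that $Z^{\circ}$ is smooth and the $\Sigma_z$ form a smooth family with distinct poles over it. For $z\in Z^{\circ}$ consider the closed real forms $\psi$ of the prescribed type with period zero on the transfers of the $A$-curves. The {\it energy} of $\psi$ is $\int|\psi|^2$, where inside the bidiscs the polar part is first subtracted from $\psi$. Up to an additive constant this is the usual regularized Dirichlet integral. Let ${\cal E}(z)$ be the minimum of the energy.

\medskip

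\noindent Step One: {\it ${\cal E}$ is locally bounded on $Z-\Pi$, and it is unbounded near $y$.}

On an unobstructed model choose a closed form of the prescribed type which equals the polar part over small discs $|u_i|<\rho$ and vanishes near the remaining nodes. Correct its periods on the transfers by closed forms on a neighborhood of $C_y$ in $S$, dual to the disc bundles over the $B$-curves. The result extends to all nearby smooth curves with bounded energy. The models over a given point form a compact set, so the first claim follows.

Now let $z_n\in Z^{\circ}$ converge to an obstructed model. On an annulus of modulus $M$, a closed form of period $c$ has energy at least $c^2M$. If the energies stayed bounded, a weak limit of the minimizers would therefore be a form of the prescribed type with no further periods around the nodes. Hence ${\cal E}(z_n)\to\infty$.

\medskip

\noindent Step Two: {\it through each $z_0\in Z^{\circ}$ passes an analytic set, defined by $r$ equations, on which ${\cal E}$ is the restriction of a pluriharmonic function.}

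By Dirichlet's principle the minimizer is ${\rm Re}\,\eta$, where $\eta$ is the meromorphic differential with the prescribed residues and ${\cal A}$-periods whose periods on ${\cal A}^{\perp}$ are real. Near $z_0$ choose a symplectic basis $A_l,B_l$ of $H_1(\Sigma,{\bf R})$ such that the $A_l$ with $l>r$ span ${\cal A}$. For $\lambda\in{\bf R}^r$ let $\eta_{\lambda}(z)$ be the differential with the prescribed data and with periods $\lambda$ on $A_1,\ldots,A_r$. It depends holomorphically on $z$.

The $A$-periods of $\eta_{\lambda}$ and its periods around the poles are real constants. By Riemann's bilinear relations its energy is the imaginary part of a fixed real linear combination of its $B$-periods and of its regularized integrals between poles. So this energy is pluriharmonic in $z$.

Let $\eta_{\lambda}(z_0)$ be the minimizer at $z_0$, and impose
$$\oint_{B_l}\eta_{\lambda}(z)=\oint_{B_l}\eta_{\lambda}(z_0),\qquad 1\leq l\leq r.$$
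On this set the periods on ${\cal A}^{\perp}$ stay real, so $\eta_{\lambda}(z)$ stays the minimizer.

\medskip

\noindent Step Three: Suppose that (\ref{codim}) fails. Choose a holomorphic map $\pi$ to ${\bf C}^{\dim R}$ such that $y$ is isolated in $R\cap\pi^{-1}(0)$. Choose a nonzero holomorphic function $\ell$ vanishing on $Z-Z^{\circ}$. Let ${\bf B}$ be a small closed ball around $y$ in a local embedding. Near $y$ we have $\Pi\subset R$. So by Step One, ${\cal E}$ is bounded on the part of $\partial{\bf B}$ where $|\pi|$ is small.

Take $z_n\to y$ with $\ell(z_n)\not=0$ and ${\cal E}(z_n)\to\infty$. The fiber of $(\pi,\ell)$ through $z_n$ meets ${\bf B}$ in a compact subset of $Z^{\circ}$, and it has dimension at least $r+1$ everywhere. By Step Two each interior point of the fiber lies on a positive dimensional analytic subset of it on which ${\cal E}(z)+|z|^2$ is strictly plurisubharmonic. So this function takes its maximum over the fiber on $\partial{\bf B}$. This bounds ${\cal E}(z_n)$, a contradiction. $\Box$

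\begin{cor}\label{cor; sep}
Let $Z$ be full, and let $C$ and $Q$ be reduced components of $C_x$ joined by an ordinary neck. Consider the {\rm separation locus}, where $C$ and $Q$ deform into different components. Each irreducible component $R$ of it is full. Every self-neck of $C$ is still smoothed in the general member of $R$.
\end{cor}

\pf Take type B with $p_2\in Q$ and with the circle $\gamma_1$ of the neck. Consider an obstructed model in which this node is smoothed. The piece containing $p_1$ is then a holomorphic curve with boundary $\gamma_1$. So $\oint_{\gamma_1}\beta=0$, contrary to (\ref{period}). Hence the node persists along $\Pi$, and $\Pi$ is the separation locus. Proposition \ref{prop; energy} with $j=1$ gives $\df(R)=0$.

Let $\gamma_2$ be a circle of a self-neck. A loop through its annulus and the $C$-part meets $\gamma_2$ once and misses $\gamma_1$. So the two circles are independent, and cutting along $\gamma_2$ does not change $\Pi$. If $\gamma_2$ vanished on $R$, the case $j=2$ would give $\df(R)<0$. $\Box$

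\section{The Free Motion of a Transversally Attached Component}\label{section; motion}

\begin{prop}\label{prop; motion}
Let $W$ be a maximal family and $x\in X$. Let $C$ be a reduced component of $C_x$ of positive genus, and let $\Theta$ be a block with limit $P\not=0$. Suppose that the necks bounding $\Theta$ lie at distinct points, and that at each of them the branch of $C$ and $P_{red}$ are smooth and transversal. Let $h$ be the genus of $\Sigma-\Theta$.

Then there is a maximal family $W_1$ of genus $h$, and a germ in $X$ through $x$ which maps onto an $h$ dimensional germ of $W_1+P$. In particular $W_1+P\subset W$.
\end{prop}

\pf At a general point of each component of $C_x$ take coordinates $(u,w)$ in which that component is $w=0$. The sheets of $\Theta$ there are the roots of a polynomial $w^n+c_1(u)w^{n-1}+\cdots+c_n(u)$. The remaining sheets are the roots of a second such polynomial. Since $X$ is normal, the Taylor coefficients of all these polynomials are holomorphic on $X$. Finitely many of them define a finite map on $(X,x)$.

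For a sufficiently divisible $N$, let $\mathfrak a$ be the ideal generated by the $(N/i)$-th powers of the Taylor coefficients of the $c_i$ belonging to $\Theta$. Take the normalized blowing up of $\mathfrak a$. Let $\Delta$ be a component of the exceptional divisor whose image $Y$ contains $x$. Along $Y$ the sheets of $\Theta$ lie exactly on $P$.

Near a general point of $\Delta$, extract a root $t$ of its equation so that we have semistable reduction. Over a transversal disc we take a regular model, with reduced nodal central fiber $T$. All orders below are orders in $t$. Let $T_{\Theta}\subset T$ be the limit of $\Theta$, including the chains inserted at its necks. Let $T_0$ be the rest of $T$, and let $d(v)$ be the distance from a component $v$ to $T_0$ in the dual graph.

For a non-contracted $v\subset T_{\Theta}$, let $f(v)$ be the order along $v$ of a local equation of its image. Let $\mu>0$ be the minimum of these numbers. By Gauss's lemma $\mathfrak a$ has order $N\mu$.

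\medskip

\noindent Step One: {\it $d(v)\geq\mu$ for every non-contracted $v\subset T_{\Theta}$.}

A path from $T_0$ to $v$ starts on a neck branch $v_0$, at a point $q\in P$. It runs through components contracted to $q$ until it first meets a non-contracted one. Let $w$ be an equation of $P_{red}$ at $q$. Extend $f$ to $v_0$ and to these contracted components as the order of $w$.

We have $f(v_0)=0$. By transversality $f$ increases by at most one along the edge leaving $v_0$. For a contracted component $v$, intersecting with the divisor of $w$ gives $\sum(f(v')-f(v))\leq 0$, the sum being over the edges $vv'$.

Fix $0<c\leq\mu$ and add these inequalities over the vertices with $f<c$. The total increase of $f$ along the edges leaving this set is at most one, and each such edge contributes a positive integer. So $f$ grows by at most one per edge until it reaches $\mu$. This proves the claim.

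\medskip

\noindent Step Two: Choose a maximal isotropic system of cycles on $\Sigma$, consisting of vanishing cycles and of $A$-curves on the components of $T$. We may arrange that $g-h$ of them span those lying in $\Theta$, where $g$ is the genus of $W$. Call the others $A_1,\ldots,A_h$. Let $\alpha_1,\ldots,\alpha_h$ be the members of the dual basis of relative differentials which correspond to the $A_l$. We claim that {\it each $\alpha=\alpha_l$ has order $o(v)\geq d(v)$ along every $v$.}

Suppose not. Among the components minimizing $o(v)-d(v)$ choose one with $d(v)$ smallest. It lies in $T_{\Theta}$, and every neighbor $v'$ has $o(v')\geq o(v)$. So $t^{-o(v)}\alpha$ restricts on $v$ to a nonzero form with at most simple poles at the nodes. Its residues and its $A$-periods are zero, which is impossible.

\medskip

\noindent Step Three: By (F1), $\alpha_l$ corresponds to a meromorphic vector field $\xi_l$. On each sheet $\xi_l(w)$ equals $\alpha_l/du$ up to a unit. This has order at least $0$ on every sheet, and at least $\mu$ on the sheets of $\Theta$. Hence $\xi_l$ sends all our Taylor coefficients to functions of order at least $0$, and it sends the generators of $\mathfrak a$ to functions of order at least $N\mu$.

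Let $f_0$ be a generator of order $N\mu$. The Taylor coefficients, together with the quotients of the generators by $f_0$, map $\Delta$ generically finitely. So $d\log f_0$ and the differentials of $g-1$ of these functions form a frame of the logarithmic cotangent bundle. It follows that $\xi_l$ is holomorphic and tangent to $\Delta$.

The holomorphic functions $\pi_i=\oint_{A_i}\beta$ satisfy $\xi_l(\pi_i)=\delta_{li}$, so they are independent on $\Delta$. They are locally constant on the fibers of $\Delta\to Y$. Thus $\dim Y\geq h$.

\medskip

\noindent Step Four: The general member of $Y$ is $P+E$, where $E$ is the image of the connected curve $T_0$ of arithmetic genus $h$. So $\Gamma(E)=\dim Y=h$. Therefore $E$ moves in a full family and the dual graph of $T_0$ is a tree.

Let $G$ be the component of $E$ whose limit contains $C$, and suppose that $E\not=G$. Then $G$ has a block other than $\Theta$, with a single neck, with limit $P_0\not=0$, and of genus $\Gamma(P_0)$. This neck is transversal by (F1). Apply the first three steps to it. For each general position of $P_0$ we get a family of dimension $g-\Gamma(P_0)$ of members of $W$ containing $P_0$. As $P_0$ moves we obtain a $g$ dimensional family of non-integral members of $W$, which is absurd. So $E$ is integral. $\Box$

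\subsection{The Splittable Families}

Let $\varphi:S'\dashrightarrow S$ be a cover. Since $\varphi^{\ast}\omega$ has no zeros, $\varphi$ is \'etale outside its finitely many points of indeterminacy. For a general $F'\in|3H'|$, the curve $F=\varphi(F')$ is a general member of a maximal family, and it is nodal.

\begin{defin}\label{defin; split}
A maximal family $W$ is {\rm $\varphi$-splittable} if $X$ contains a full family whose general member is $C_1+F$, where $F=\varphi(F')$ is as above and $C_1$ is integral of gonality at least four, with a neck $q\in C_1\cap F$ of the following kind. Let $C_1'$ be the component of $\varphi^{-1}(C_1)$ through the point of $F'$ over $q$. Then $C_1'$ meets any given integral curve $J'\subset S'$ in at least two general points of $J'$ with distinct images in $S$.
\end{defin}

\begin{lemm}\label{lemm; swap}
In this situation let $P$ be a fixed curve. Let $z\in F\cap P$ lift to a point of $F'\cap J'$, where $J'$ is a component of $\varphi^{-1}(P)$. Let $z'$ be one of the general points of $C_1'\cap J'$. Then there is a loop in $W$ whose monodromy on the intersection with $P$ takes $z$ to $\varphi(z')$ and fixes the other points of $C_1\cap P$.
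\end{lemm}

\pf Fix $C_1$. The triples consisting of $F'$, a point of $F'\cap J'$ and a point of $F'\cap C_1'$ form a variety with a single component dominating $|3H'|$, because $3H'$ is very ample. So we can move $F'$ to a general member through $z'$, in such a way that the lifts of $z$ and $q$ both arrive at $z'$.

The curve $C_1+F$ is still nodal. By (F2) the parameter $s$ of the neck $q$ is part of a coordinate system on $X$, and it vanishes on the curves $C_1+F$. The nearby curves $uw=s$ meet $P_{red}$ in two points near $\varphi(z')$. Their discriminant has differential a nonzero multiple of $ds$. A small loop around the discriminant exchanges these two points and fixes all others. We then return along the same path. $\Box$

\begin{prop}\label{prop; lift}
Let $W'$ and $W$ be maximal families with $W'+P\subset W$ for some $P\geq 0$. If $W'$ is $\varphi$-splittable, so is $W$.
\end{prop}

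\pf We use induction on the difference of the genera $g-g'$. Let $x\in X$ lie over $C+P$, with $C$ general in $W'$. By (F3) and (F1), $C$ is smooth and transversal to $P_{red}$ wherever they meet.

It suffices to find a maximal family $W''$ of genus strictly between $g'$ and $g$, with $C+P'\in W''$ for some $P'\leq P$ and $W''+P''\subset W$ for some $P''$. Indeed there are finitely many possible $W''$ and $P'$, so $W'+P'\subset W''$, and the induction applies twice.

\medskip

\noindent Case I: Two blocks have nonzero limits. Proposition \ref{prop; motion}, applied to one of them, gives such a $W''$.

\medskip

\noindent Case II: One block has at least three necks. Two of its circles $\gamma_1,\gamma_2$ are independent. Let $\Pi_0$ be a component through $x$ of the locus of type A with $j=2$. By proposition \ref{prop; energy} the two classes do not both vanish at its general point.

Some fixed $\gamma_1+c\gamma_2$ does vanish on $\Pi_0$. Proposition \ref{prop; energy} with $j=1$ applies to this class without change. So $\Pi_0$ lies in a proper full family $\Pi_1$. Let $W''$ be the family of the component of its general member whose limit contains $C$. Its genus is less than $g$. If its genus were $g'$, we would have $W''=W'$, and both circles would vanish on $\Pi_1$. So $W''$ is as required.

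\medskip

\noindent Case III: There are at most two necks. Let $C$ degenerate to the curve $C_1+F$ of definition \ref{defin; split}, and lift the path to $X$. By lemma \ref{lemm; swap} we may choose the path so that these necks land on $C_1$. At the end point over $C_1+F+P$, the curve $F$ is not attached to $P$. So it is the limit of a block of $C_1$.

Proposition \ref{prop; motion} deforms $C_1+P$ to a general member $C_2$ of a maximal family, with $F$ fixed. As $F$ varies we get a full family of curves $C_2+F$. The neck $q$ persists, and so do the required intersections with each $J'$. The gonality of $C_2$ is at least four by (F3). Hence $W$ is $\varphi$-splittable. $\Box$

\section{The Covers and the Triple Point Move}\label{section; cover}

A cover embeds the transcendental lattice of $S$, with its form multiplied by $k$, into that of $S'$. So $S'$ has Picard rank one and $e'\leq k^{21}e$. If $\varphi^{\ast}H=lH'$, then $le'=ae$ and $ke\leq l^2e'$. If a maximal family of positive genus lifts to $\varphi$, the lifted curves avoid the points of indeterminacy by (F1). For such a family, of degree $m$ and genus $g$, we thus have
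\begin{equation}\label{bound}
2g-2\leq e'(m/a)^2\leq em^2/k,\qquad e'\leq k^{21}e.
\end{equation}
So $k$, $e'$ and $a$ are bounded in terms of $e$ and a lower bound for $(g-1)/m^2$.

\begin{lemm}\label{lemm; cover}
Let $W$ be a maximal family of gonality greater than $84$.

(i). We have $W=\varphi_{\ast}W'$ for a cover $\varphi$ and an unliftable maximal family $W'$ on $S'$, and every lift of $W$ factors through this one. We call it the {\rm maximal lift}.

(ii). If $W$ is unliftable, the variety of curves in $W$ with marked branches through two general points of $S$ is irreducible.
\end{lemm}

\pf Let $Y$ be an irreducible variety which is generically finite and dominant over $W$, or else a component of the variety of curves with a marked branch through a very general point $z$. Let $\tilde S\to S$ be a smooth model of the algebraic closure of ${\bf C}(S)$ in the function field of the universal curve over $Y$. The general curve $\Sigma$ lifts to $\tilde S$. The forms $\alpha_v$ fill $H^0(\omega_{\Sigma})$ or $H^0(\omega_{\Sigma}(-z))$. By (F1) the effective divisor $K_{\tilde S}$ meets $\Sigma$ at most once, and only over $z$.

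Let $C'$ be the image of $\Sigma$ in the minimal model $S'$, and let $K$ be the canonical class of $S'$. Then $K\cdot C'\leq 1$ and $C'^2\geq 2g-3$. The Hodge index theorem gives $K^2=0$.

Suppose that $K$ is not numerically trivial. Then $S'$ is elliptic and $K$ is numerically $\lambda$ times a fiber. Here $\lambda\geq 1/42$, and $\lambda\geq 2$ if the base has genus at least two. So $\Sigma$ has degree at most $42$ over a curve of genus at most one, contrary to its gonality.

Hence $K$ is numerically trivial. The transcendental lattice of $S'$ has rank at least $21$, so $S'$ is a $K3$ surface. The points of indeterminacy of $S'\dashrightarrow S$ go to rational curves, which miss $z$. So $C'$ avoids these points. By (F2), $C'$ moves in a maximal family whose image is $W$. Thus $W$ lifts to $S'$.

For (i), use (\ref{bound}) to choose a generically finite $Y$ for which this cover has the largest degree. Any other lift is defined over a further finite extension of $Y$, so it factors through $S'$.

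For (ii), the map $\tilde S\to S$ is birational for both kinds of $Y$. Taking $Y=W$ shows that the variety of curves marked at $z$ is irreducible. Taking this variety as $Y$ gives the claim. $\Box$

\medskip

If $W_1+P\subset W$, the general member of $W_1$ being a reduced component, then $W_1$ lifts to every cover to which $W$ lifts. So the maximal lift of $W_1$ dominates that of $W$.

\begin{prop}\label{prop; move}
Let $R\subset X$ be a closed full family whose general member has reduced components $C$ and $Q$, joined by $\nu\geq 1$ necks. Assume that $g(Q)\geq 2$ and that $C$ has gonality greater than $84$. Let $C'$ be its maximal lift, on a cover of degree $k$. Suppose that either $C$ has a self-neck, or $C'$ is singular and $\nu\geq k+2$.

Then there is a full family $R^+\subset X$ with $\dim R^+>\dim R$. It passes through a point of $R$ at which $C$ and $Q$ are each general in their families. Along $R^+$ they deform into two different reduced components, joined by an ordinary neck.
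\end{prop}

\pf The $\nu$ necks are ordinary by (F1). If $C$ has a self-neck, apply corollary \ref{cor; sep}. Assume from now on that it has none.

\medskip

\noindent Step One: Two of the necks lift to points of $C'\cap Q'$, for the same component $Q'$ of $\varphi^{-1}(Q)$. Consider the quadruples $(C',Q',z_1,z_2)$, where $z_1\not=z_2$ lie in $C'\cap Q'$. They form a fiber product over $S'\times S'$. The factor belonging to $C'$ maps smoothly by (F1), and its general fiber is irreducible by lemma \ref{lemm; cover}. The factor belonging to $Q'$ is irreducible and dominant, because $g(Q)\geq 2$. So only one component of the fiber product dominates the pairs $(C',Q')$.

This component contains the configurations in which $Q'$ passes through a node of $C'$, with $z_1$ and $z_2$ on its two branches. By (F1) we may take the node to be a general point of a general $Q'$, the three branches to be transversal, and all other intersections of $C$ with the other components to be transversal.

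Since $X\to W$ is finite, we obtain a point $x\in R$ at which $C+Q$ has an ordinary triple point absorbing two necks. A third neck remains ordinary; call its circle $\gamma_0$. Let $\gamma_1,\gamma_2$ be the circles of $C$ at the triple point, and let $\gamma_Q$ be that of $Q$. Because of the third neck, $\gamma_1$ and $\gamma_2$ are independent. We have $\gamma_Q=\pm(\gamma_1+\gamma_2)$.

\medskip

\noindent Step Two: Near the triple point a general curve has exactly one node. Its position is a holomorphic function on the normal germ $(X,x)$. Blow up this moving point and remove twice the exceptional curve from the total transform. At $x$ there remain the exceptional curve and three branches transversal to it. By lemma \ref{lemm; hensel}, one equation makes the branch of $Q$ split off. Let $Z$ be a component of its zero set.

The class $\gamma_Q$ vanishes on $Z$, and $\dim Z=g-1$. So $Z$ is full, and no class independent of $\gamma_Q$ vanishes at its general point. In particular the node of $C$ is smoothed along $Z$.

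If $\gamma_0$ vanishes on $Z$, then $\gamma_0\cup\gamma_Q$ separates the $C$-part from the $Q$-part, and we take $R^+=Z$. Otherwise we take a component of the separation locus in $Z$ and use corollary \ref{cor; sep}. In both cases $R^+$ is full and the node of $C$ is smoothed along it. Hence $\dim R^+=\Gamma(R^+)>\Gamma(C_x)=\dim R$. $\Box$

\section{The Inductive Proof}\label{section; proof}

In this section $\epsilon>0$ is fixed, $m$ is large, and $b=\lfloor m^{2/3}\rfloor$. The implied constants, and the positive constants called $c$, depend only on $e$ and $\epsilon$.

\begin{lemm}\label{lemm; convex}
Let $\theta(n)=\lambda n^2+\lambda'n$, with $\lambda>0$ and $\lambda'\geq 0$. Consider a divisor of degree $n$ which is a limit of integral curves of genus $g\geq\theta(n)$, and suppose that $\Gamma\geq g-\Lambda$. Then its reduced components $C_i$ have total genus at least $g-2\Lambda-n$. If $g(C_i)<\theta(\deg C_i)$ for all of them, then
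$$n-\max\deg C_i\leq (2\Lambda+n)/(\lambda n).$$
\end{lemm}

\pf By (F3) the multiple components have total genus at most $\Lambda+n$. For the second claim use $\theta(n)-\sum\theta(\deg C_i)\geq\lambda n(n-\max\deg C_i)$. $\Box$

\subsection{The Existence of an Ordinary Neck}

\begin{prop}\label{prop; neck}
Let $W\subset|mH|$ be a maximal family of genus $g\geq\epsilon em^2$. Then for some $x\in X$ the divisor $C_x$ has reduced components $C$ and $Q$ of genus at least two, joined by an ordinary neck, with $\deg C\geq cm$ and $\deg Q=O(b)$.
\end{prop}

\pf Put $\theta_1(n)=\epsilon e(n^2+mn)/2$. Consider the closed families $Z\subset|nH|$ with integral general member such that
$$g(Z)\geq\theta_1(n),\qquad \df(Z)\leq (m-n)/b,\qquad Z+P_0\subset W\ \mbox{ for a fixed }P_0\geq 0.$$
The family $W$ is one of them. Choose one with $n$ minimal, replace it by its normalization, and put $\sigma=\df(Z)+1=O(m/b)$. From $\theta_1(n)\leq p_a(n)$ we get $n\geq cm$.

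\medskip

\noindent Step One: {\it a curve of degree $O(b)$ splits off.}

Let $D\in|bH|$ be general. Containing $D$ is a linear condition of codimension at most $ebn$. So the members of $Z$ containing $D$ include a family $Y$ of dimension at least $g(Z)-O(bm)$. By lemma \ref{lemm; convex} its general member has a reduced component of degree at least $cm$.

At a general point of $Y$ take type B with $j=0$, with $p_1$ on this component and $p_2\in D$. Let $R\supset Y$ be a component of $\Pi$, and let $y$ be a general point of $R$. Proposition \ref{prop; energy} gives $\df(R)\leq\sigma$.

The divisor $C_y$ has a component $C$ passing near $p_1$, and another component $Q$ whose limit contains $D$. Both have degree at least $b$, so every component has degree at most $n-b$. With the others fixed, each reduced component moves in a family of defect at most $\sigma\leq(m-n+b)/b$. By the minimality of $n$,
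\begin{equation}\label{minimal}
g(C_i)<\theta_1(\deg C_i)\quad\mbox{for every reduced component $C_i$ of $C_y$.}
\end{equation}
Lemma \ref{lemm; convex} now gives $C_y=C+P$ with $\deg P=O(b)$. So $g(C)\geq cm^2$, and $C$ has gonality at least $cm$ by (F4). Apply lemma \ref{lemm; bad} with $E=P+P_0$. It gives
\begin{equation}\label{contact}
\sum_{q\ bad}I_q(C,P)=O(\sigma b)=O(m).
\end{equation}
At the other points $I_q(C,P)\leq\deg P$. So $I_q(C,P)=O(m)$ for every $q$.

\medskip

\noindent Step Two: {\it $Q$ is a reduced component.}

Consider the irreducible germs at $y$ which contain $R$, are not contained in $\Pi$, and have defect at most $\df(Z)$. Let $Z'$ be one of minimal dimension. We use the curve $\Sigma$ and the blocks of $Z'$. All the sheets near $p_2$ lie on $\Sigma$.

For $q\in C\cap P$ let $\gamma_q$ be the sum of the circles of $C$ at $q$. Let $Z_q\subset Z'$ be a component containing $R$ of the locus of lemma \ref{lemm; hensel} at $q$. It has codimension $O(m)$. We claim that $Z_q\subset\Pi$ for some $q$.

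Suppose that some $\gamma_q$ is nonzero in homology. It vanishes on $Z_q$. By proposition \ref{prop; energy} of type A, $Z_q$ lies in a proper subgerm of $Z'$ of defect at most $\df(Z)$. By the minimality of $Z'$ this subgerm lies in $\Pi$.

Suppose instead that all the $\gamma_q$ are zero. Then each block is attached to the $C$-part over a single point $q$. Take the point belonging to a block which contains a sheet of $Q$. Along $Z_q$ this sheet is separated from $C$, so again $Z_q\subset\Pi$.

Near $y$ we have $\Pi=R$. Hence $R$ has codimension $O(m)$ in $Z'$, and $\Gamma(Z')-\Gamma(R)=O(m)$. If $Q$ were multiple, (F3) would give
$$\Gamma(Z')-\Gamma(R)\geq g(Q)-1\geq g(D)-1\geq b^2.$$
This is impossible for large $m$, as $b^2$ is about $m^{4/3}$.

\medskip

\noindent Step Three: {\it some point of $C\cap Q$ which is not bad is a neck.}

Suppose not. Impose the equations of lemma \ref{lemm; hensel}, for $Q$ and $C_y-Q$, at all the other points where these two divisors meet. By (\ref{contact}) there are $O(b^2+m)=O(b^2)$ equations. They separate $Q$ from $C$, so their zero set lies in $R$. Therefore $g(C)\geq g(Z)-O(b^2)$. On the other hand
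$$\theta_1(n)-\theta_1(\deg C)\geq\epsilon emb/2,$$
which is much larger than $b^2$. This contradicts (\ref{minimal}).

The neck we have found is an ordinary node of $C_y+P_0$, and it is smoothed in $Z+P_0$. So it is an ordinary neck at a point of $X$ over $C_y+P_0$. $\Box$

\subsection{The Uniqueness of the Unliftable Family}

\begin{prop}\label{prop; unique}
For all $e$ and $\epsilon>0$ there is a constant $B=B(e,\epsilon)$ with the following property. If $g\geq\theta(m)=\epsilon em^2+Bm$, then $|mH|$ contains at most one unliftable maximal family of genus $g$. Such a family contains $W_0+|3H|$, where $W_0$ is an unliftable maximal family of gonality greater than $84$.
\end{prop}

\pf For $\epsilon\geq 1/2$ and $B=2$ the statement is vacuous. So we may assume it for $2\epsilon$, on all $K3$ surfaces of Picard rank one.

Choose $B\geq B(e',2\epsilon)$ for all $e'\leq\epsilon^{-21}e$. Enlarge $B$ so that $\theta(m)\leq p_a(m)$ forces $m$ to be large. The estimates below do not depend on $B$. We argue by induction on $m$.

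Call a maximal family {\it good} if its maximal lift $W'$ contains $W_0'+|3H'|$, with $W_0'$ unliftable and of gonality greater than $84$. A good family is $\varphi$-splittable for its maximal lift $\varphi$, since in definition \ref{defin; split} we may take $C_1'$ to be a general member of $W_0'$.

A family of degree $n<m$ and genus at least $\theta(n)$ is good. If it is unliftable this is the induction hypothesis on $m$. Otherwise (\ref{bound}) gives $en^2\geq 2e'(n/a)^2$, and the statement for $2\epsilon$ applies on $S'$. A family whose maximal lift is a complete linear system of large degree is good as well. All the covers below arise from families with $g-1\geq\epsilon en^2/2$, so they satisfy $k\leq 1/\epsilon$ and $a\leq\epsilon^{-11}$.

Let $W$ be unliftable, of degree $m$ and genus $g\geq\theta(m)$.

\medskip

\noindent Step One: {\it $W$ is $\varphi$-splittable for some such cover $\varphi$.}

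By proposition \ref{prop; lift} it suffices to find a good family $W'$ with $W'+P\subset W$. Suppose that there is none.

Take $x$, $C$ and $Q$ as in proposition \ref{prop; neck}. The curves containing $Q$ have codimension $O(bm)$, and near $x$ they lie in the separation locus. By corollary \ref{cor; sep} there is a full family $R\subset X$ of dimension at least $g-O(bm)$ whose general member has reduced components $C$ and $Q$ of genus at least two, joined by an ordinary neck, with $\deg C\geq cm$. Among such families choose $R$ closed and of maximal dimension.

No reduced component moves in a good family. So by lemma \ref{lemm; convex} we have $t=m-\deg C=O(b)$, and $g(C)\geq g-O(bm)$. The maximal lift of $C$ is singular, for otherwise its family would be good. By proposition \ref{prop; move} and the maximality of $R$, the number $\nu$ of necks between $C$ and $Q$ is at most $k+1$.

By corollary \ref{cor; sep} and maximality, $R$ is the whole separation locus near its general point. Lemma \ref{lemm; hensel} splits off $Q$ by at most $\nu+et^2$ equations. Hence
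$$g-\nu-et^2\leq\dim R\leq g(C)+et^2.$$
Now $\theta(m)-\theta(m-t)\geq\epsilon emt$, while $\nu$ is bounded and $1\leq t=O(m^{2/3})$. So $g(C)\geq\theta(m-t)$, and the family of $C$ is good. This is a contradiction.

\medskip

\noindent Step Two: {\it $W$ contains $W_2+|3H|$ with $W_2$ unliftable.}

Consider the full families in $X$ whose general member is $C+Q$, with $C$ and $Q$ integral of gonality at least four and $\deg Q\leq 3\epsilon^{-11}$. They exist by Step One, and in each of them $g(C)\geq g-O(m)$. Choose one for which the maximal lift $\varphi$ of $C$ has the least degree $k$. Subject to this, make its dimension maximal.

By corollary \ref{cor; sep} there are no self-necks. There are $\nu\geq 2$ necks, by (\ref{period}). Proposition \ref{prop; move} does not increase $k$, so either $\nu\leq k+1$ or the lift $C'$ is smooth. In the first case $g(C)\geq g-O(1)\geq\theta(\deg C)$. In both cases the family of $C$ is good.

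Let $Q_i$ be the components of $\varphi^{-1}(Q)$, and let $\nu_i$ be the number of necks lifting to $C'\cap Q_i$. Degenerate $C'$ to a general $C_0'+F'\in W_0'+|3H'|$. By lemma \ref{lemm; swap} on $S'$ we may arrange, for every $i$, that at least $\min(\nu_i,2)$ of these necks land on $C_0'$.

We reach a nodal curve $C_0+F+Q$ in $W$, with at least two necks between $C_0$ and $Q$. By (F2) we can smooth these necks inside $W$ while keeping $F$. This gives a full family of curves $C_2+F$, with $C_2$ integral. It is one of the families under consideration.

The maximal lift of $C_2$ is dominated by that of $C_0$, which is $\varphi$. By the minimality of $k$ it equals $\varphi$. The lift of $C_2$ specializes to a lift of the nodal curve obtained by joining $C_0$ and $Q$ at their necks. After an automorphism of $S'$ over $S$, this lift takes $C_0$ to $C_0'$.

So $Q$ is the birational image of one $Q_i$, and all the necks on $C_0$ lift to that $Q_i$. By our arrangement all $\nu$ necks do. Thus the original curve $C+Q$ lifts to $S'$ together with its necks. By (F2) on $S'$ and on $S$, the family $W$ lifts to $\varphi$. Therefore $k=1$. So $F$ is general in $|3H|$ and the family $W_2$ of $C_2$ is unliftable.

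\medskip

\noindent Step Three: Choose such a $W_2$ of maximal genus. By proposition \ref{prop; move} there are no self-necks, and either $\nu=2$ or $C_2$ is smooth. Since $g=g(C_2)+p_a(3)+\nu-1$,
$$g(C_2)=\min\bigl(g-p_a(3)-1,\ p_a(m-3)\bigr).$$
So either $W_2=|(m-3)H|$, or $g(C_2)\geq\theta(m-3)$ and the induction hypothesis applies. In both cases $W_2$ and $\nu$ are determined by $m$ and $g$. The gonality of $W_2$ exceeds $84$ by (F4).

As $F$ varies, the monodromy on $C_2\cap F$ is the full symmetric group, by the uniform position theorem ([ACGH], chapter III). So the general curves $C_2+F$, with $\nu$ marked points of $C_2\cap F$, form an irreducible variety. By (F2) each marked curve determines a single smooth germ of dimension $g$, and this germ varies continuously with the marked curve. All these germs therefore lie in one maximal family, and that family is $W$. $\Box$

\subsection{The Proof of the Main Theorem}

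\noindent Proof of the main theorem: For large $m$, the inequality $g\geq\epsilon p_a(m)$ puts us in the range of proposition \ref{prop; unique} for $\epsilon/4$. So there is at most one unliftable component.

For existence, take general members $F_1,\ldots,F_m$ of $|H|$. Smooth a set of nodes of their union which includes a cycle through all the components. By (F2) this gives a maximal family of any genus from $mp_a(1)+1$ to $p_a(m)$, and this family contains the general union $F_1+\cdots+F_m$. If it lifted to a cover $\varphi$, some component of $\varphi^{-1}(F_1)$ would map birationally to $F_1$. But $\varphi^{-1}(F_1)$ is irreducible by Bertini's theorem, so $k=1$. This proves (i).

By lemma \ref{lemm; cover} every component has a maximal lift, unique up to isomorphism. Its cover satisfies the conditions in (ii). For any cover satisfying these conditions, (\ref{bound}) bounds $e'$ and $a$ in terms of $e$ and $\epsilon$. It also gives $g\geq\epsilon(1+e'(m/a)^2/2)$. After enlarging $m_0$, part (i) therefore applies on $S'$. The image of the unliftable component there is a maximal family of genus $g$, whose maximal lift is $\varphi$. This proves (ii). $\Box$

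\medskip

\noindent Proof of corollary \ref{cor; irr}: A cover of degree two would give a nontrivial involution of $S'$ preserving the two-form. Since $S'$ has Picard rank one, it would act trivially on $H^2(S',{\bf Z})$, contrary to the Torelli theorem. So a nontrivial cover has $k\geq 3$. By (\ref{bound}) a liftable component then has $g-1\leq(p_a(m)-1)/3$. This gives (i).

For (ii), a cover of degree greater than one produces a second component in genus $1+e'(m/a)^2/2$, for all large multiples $m$ of $a$. This genus is at least a fixed fraction of $p_a(m)$. The other implication is immediate from the main theorem. $\Box$

\section{Appendix: The Relationship with the Enumeration of Nodal Curves}

Finitely many curves of $V(m,g)$ pass through $g$ general points of $S$. For a small number of nodes these are the curves counted by the universality theorem and by the G\"ottsche--Yau--Zaslow formula.

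Over each component of $V(m,g)$, the variety of curves with $g$ marked points is irreducible, and by (F1) it dominates $S^g$. So the orbits of the monodromy group of this enumerative problem correspond to the components. In Dedieu's range the main theorem identifies the orbits with covers. When $S$ has no nontrivial cover, all the curves being counted are conjugate over the function field of the $g$ points. This is parallel to the result of Zahariuc [Za] for primitive classes on abelian surfaces, where isogenies account for the components.

Our argument does not reach the genera $g=o(m^2)$, because proposition \ref{prop; neck} uses a family whose dimension is a fixed fraction of that of the linear system. In particular it says nothing about the rational curves of the Yau--Zaslow formula. Nor does it decide whether a special $K3$ surface of Picard rank one can have a nontrivial cover.

\end{document}
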